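\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}{Fact}

\def\f{\mathbb F}\def\q{\mathbb Q}\def\z{\mathbb Z}\def\one{\mathbf 1}
\def\ga{\mathfrak a}\def\fg{\mathfrak g}\def\gk{\mathfrak k}\def\gs{\mathfrak s}
\def\ft{\mathfrak t}\def\gp{\mathfrak p}
\def\gT{\mathfrak T}\def\gY{\mathfrak Y}\def\gZ{\mathfrak Z}
\def\A{\mathcal A}\def\B{\mathcal B}\def\F{\mathcal F}\def\G{\mathcal G}\def\L{\mathcal L}
\def\M{\mathcal M}\def\O{\mathcal O}\def\P{\mathcal P}\def\R{\mathcal R}\def\X{\mathcal X}
\def\End{\operatorname{End}}\def\Hom{\operatorname{Hom}}\def\Lie{\operatorname{Lie}}
\def\GL{\operatorname{GL}}\def\SL{\operatorname{SL}}\def\SU{\operatorname{SU}}
\def\Sp{\operatorname{Sp}}\def\Spec{\operatorname{Spec}}\def\Spf{\operatorname{Spf}}
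\def\Mot{\operatorname{Mot}}\def\Fam{\operatorname{Fam}}\def\Gr{\operatorname{Gr}}
\def\cl{\operatorname{cl}}\def\tr{\operatorname{tr}}\def\gr{\operatorname{gr}}
\def\ord{\operatorname{ord}}\def\slo{\operatorname{sl}}

\title[Algebraicity of Tate loci]{Algebraicity of Tate loci for abelian varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Subject Classification (2020): 14K10, 14L05, 14F30, 14C25}

\begin{document}

\begin{abstract}
Let $A$ be an abelian scheme over $k[[t]]$ in characteristic $p$, and let $\alpha$ be an algebraic cycle on the special fibre whose crystalline class extends over $k[[t]]$. We show that $A$ comes from a family over a smooth algebraic variety on which the crystalline class and all $\ell$-adic classes of $\alpha$ extend. This is the analogue, for abelian schemes, of the algebraicity of Hodge loci. No condition is imposed on $p$, on the Newton polygon, or on the cycle.
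\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y\to S$ be a smooth projective family of complex varieties, and let $\alpha$ be an algebraic cycle on a fibre $Y_x$. The nearby points at which the class of $\alpha$ stays a Hodge class form an analytic germ. Grothendieck's variational conjecture implies that this germ is algebraic, and Cattani, Deligne and Kaplan \cite{CDK} proved its algebraicity unconditionally. For abelian schemes there is a classical reason: the stabilizer of the class defines a Shimura subvariety of Siegel space.

Now let $k$ be an algebraically closed field of characteristic $p$, and let $\f\subset k$ be the algebraic closure of $\f_p$. Consider an abelian scheme $A$ over $k[[t]]$ and a cycle $\alpha$ of codimension $r$ on its special fibre $A_0$. We say that the crystalline class $\cl_p(\alpha)$ \emph{extends} if it is the fibre of a horizontal section of $H^{2r}_{cris}(A/W(k)[[t]])[\frac1p]$. This is the analogue of staying a Hodge class. The crystalline variational Tate conjecture (cf.\ \cite{Mo}) predicts that the class then comes from a cycle on $A$. Such a cycle would be defined over an algebraic variety, and it would constrain the $\ell$-adic monodromy there.

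The classical reason for algebraicity is not available in this setting. B\"ultel \cite{Bu1}, in response to a question of Pink, found abelian schemes whose monodromy has arbitrary simple factors. So the stabilizer of $\alpha$ need not carry any Shimura datum. We prove that the predicted algebraicity holds nevertheless.

\begin{thm}\label{main}
Let $A$ be an abelian scheme over $k[[t]]$, and let $\alpha$ be a cycle of codimension $r$ on $A_0$ whose crystalline class extends. After a finite extension of $k[[t]]$ there exist a smooth $\f$-variety $Z$, an abelian scheme $\pi:Y\to Z$ and a morphism $f:\Spec k[[t]]\to Z$ with $f^*Y\cong A$, such that:
\begin{itemize}
\item[(i)] $\cl_p(\alpha)$ is the fibre of a horizontal, Frobenius invariant section of the $F$-isocrystal $R^{2r}\pi_{cris*}\O(r)$ on $Z$;
\item[(ii)] for every $\ell\neq p$, $\cl_\ell(\alpha)$ is the fibre of a global section of $R^{2r}\pi_*\q_\ell(r)$.
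\end{itemize}
\end{thm}

By an arc at a point $x$ of a $k$-variety we mean a $k[[t]]$-valued point that reduces to $x$.

\begin{cor}\label{locus}
Let $Y\to S$ be a polarized abelian scheme over a $k$-variety, let $x\in S(k)$, and let $\alpha$ be a cycle on $Y_x$. There is a countable family of formal branches at $x$ of closed subvarieties of $S$ with the following property: $\cl_p(\alpha)$ extends along an arc at $x$ if and only if the arc lies in one of these branches.
\end{cor}

\begin{cor}\label{mono}
In the situation of theorem \ref{main}, the connected $\ell$-adic monodromy group of the generic fibre of $A$, taken over any field of definition that is finitely generated over $\f$, fixes $\cl_\ell(\alpha)$.
\end{cor}

\subsubsection*{Comments and an example:}
Corollary \ref{mono} bounds global monodromy by a condition on a matrix of power series. Let $(A_0,\lambda)$ be a polarized supersingular abelian variety over $\f$ with isocrystal $(N,\phi)$. Let $I$ be any $\q$-subgroup of the unitary group of $\End^0(A_0)$. Suppose that the isocrystal of a polarized deformation $A$ has Frobenius $g(t)\phi$, with $g\in I(W(\f)[[t]][\frac1p])$ and $g(0)=1$. The even tensors fixed by $I$ are spanned by algebraic classes, and they are horizontal. Hence the connected $\ell$-adic monodromy group of $A$ lies in $I_{\q_\ell}$. An inclusion of this kind is the main step of \cite{Bu1}. There it is obtained for special deformations with a very short range of slopes, by converting the tensors into endomorphisms of auxiliary abelian varieties.

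We do not prove that the cycle itself deforms. Our proof uses two recent results, the Hodge conjecture for CM abelian varieties \cite{OA1} and the algebraicity of specialized Hodge classes \cite{OA2}. They enter only through fact \ref{motives} below.

\subsubsection*{Outline of the proof:}
Let $\fg$ be the derived algebra of the stabilizer of $\alpha$. Suppose first that Frobenius acts trivially on $\fg$; we call this the basic case. Then $\fg$ is the Lie algebra of a $\q$-group $I$. In section \ref{basic} we construct a formal scheme of deformations with $I$-structure and divide it by an arithmetic subgroup of $I$. Generalized Hasse invariants cut the quotient down, one dimension at a time, until only complete varieties remain. This bounds the number of sections of powers of the Hodge bundle, and the bound forces the quotient to be algebraic.

The general case is reduced to the basic one in section \ref{curves}. For a subalgebra of $\fg$ of type $A$ we build an algebraic curve through the given point on which all invariants of $\fg$ extend. Finitely many such curves lead to a basic point, and we carry the given deformation along them.

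\subsubsection*{Related work:}
For divisors, theorem \ref{main} follows from the work of de Jong \cite{dJ2} and Morrow \cite{Mo}. At ordinary points one can use canonical lifts and Noot's description of Shimura subvarieties in Serre--Tate coordinates \cite{No}. Jiang \cite{Ji} and Jiang--Shankar \cite{JS} study a converse question for generically ordinary families: they start from an algebraic family and ask whether its monodromy group is rational. Further families that do not come from characteristic $0$ are constructed in \cite{Bu2,Bu3}.

Several of our tools are borrowed. The choice of signatures in lemma \ref{tensor} is modelled on the exterior powers of \cite{Bu1}, and lemma \ref{dwork} uses the descent of Dwork's trivialization found there. Lemma \ref{hecke} is an argument of Chai \cite{Ch}. Proposition \ref{formal} adapts an idea of B\"ultel and Pappas \cite{BP} to groups without a minuscule cocharacter. The transport along curves is suggested by Oort's product structure \cite{Oo2}. Proving algebraicity by counting sections goes back to Siegel and, for formal schemes, to Hartshorne \cite{Ha}.

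\section{Structures and their Deformations}

For a perfect $\f$-algebra $R$ we put $L_R=W(R)[\frac1p]$, and $L=L_\f$. The letter $\A$ denotes a fine moduli scheme over $\f$ of polarized abelian varieties with level structure. Dieudonn\'e modules and displays are contravariant. A \emph{Dieudonn\'e lattice} in an isocrystal $(N,\phi)$ over $R$ is a finite projective $W(R)$-module $M$ with $M[\frac1p]=N$ and $pM\subset\phi M\subset M$. The letter $E$ denotes a CM field such that all places of its real subfield $E^+$ over $p$ split in $E$. We put $d_v=[E_v:\q_p]$, and we let $\Sigma$ contain one place from each conjugate pair over $p$.

\subsection{Known results}
Let $\Mot$ be the category of numerical motives generated by abelian varieties over $\f$.

\begin{fact}\label{motives}
{\rm(a)} $\Mot$ is semisimple and Tannakian, and $\ell$-adic and crystalline cohomology are fibre functors on it. For $\ell\ne p$ the space $\Hom(\one,M)\otimes\q_\ell$ consists of the classes fixed by a power of Frobenius. {\rm(b)} $\Mot$ has a polarization for which the Weil pairings of polarized abelian varieties are positive. Thus duals, tensor products and restrictions of positive forms are positive, and in particular non-degenerate. {\rm(c)} A Hodge class on an abelian variety over $\q^{ac}$ with good reduction specializes to a single algebraic class, simultaneously in all realizations.
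\end{fact}

Parts (a) and (b) follow from \cite{OA1} by \cite{Mi1,Mi2}, and (c) is \cite{OA2}. A motive $\chi$ of rank one over $E$ and of weight $w$ has slopes $\slo_v\chi\in d_v^{-1}\z$ with $\slo_v\chi+\slo_{\bar v}\chi=w$. By (a) and Kronecker's theorem the slopes determine $\chi$. By the Shimura--Taniyama formula all such slopes occur. If $w=1$ and the slopes lie in $[0,1]$, then $\chi$ is the $h^1$ of an abelian variety.

\begin{fact}\label{dieu}
{\rm(a)} Over a perfect ring $R$, $p$-divisible groups are equivalent to Dieudonn\'e modules (Gabber, see \cite{La}). Over $R/t$ the Dieudonn\'e functor is fully faithful up to isogeny \cite[Theorem A]{SW}. {\rm(b)} Formal $p$-divisible groups, and dually unipotent ones, are classified by their displays \cite{Zi,La}. {\rm(c)} Over a valuation ring with algebraically closed fraction field, a $p$-divisible group with constant Newton polygon is isogenous to a constant one \cite[Proposition 4.3.13]{CS}. {\rm(d)} On a smooth variety, a morphism of $F$-isocrystals that is given over the generic point extends to the whole variety (\cite[Theorem 1.1]{dJ2}, applied in codimension one).
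\end{fact}

\begin{fact}\label{hasse}
{\rm(a)} Zarhin's construction $A\mapsto(A\times A^t)^4$ is a finite map from $\A$ to a moduli scheme of principally polarized abelian varieties. We write $\omega$ for the pull-back of the Hodge bundle; it is ample \cite{MB}. {\rm(b)} On the closure of each Ekedahl--Oort stratum, a positive power of the Hodge bundle has a section that is non-zero exactly on the stratum \cite[Theorem A]{Bo}. {\rm(c)} Over an algebraically closed field, each isogeny class of $p$-divisible groups contains a unique minimal group, and this group is determined by its $p$-kernel. Products and duals of minimal groups are minimal \cite{Oo1}.
\end{fact}

By the Ekedahl--Oort type of $A$ we mean that of $(A\times A^t)^4$.

\subsection{Classes that spread}
Let $A$ be an abelian scheme over a smooth variety, over $k[[t]]$, or over a perfect ring. A \emph{class} on $A$ is a family $s$ of morphisms $s_\ell:H^1_\ell(A)^{\otimes2r}\to\one(-r)$, one for each prime $\ell$. These are morphisms of lisse sheaves if $\ell\neq p$, and of $F$-isocrystals if $\ell=p$. Cycles define classes by Poincar\'e duality.

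\begin{defn}
A pair $(A,s)$ over an algebraically closed field $\Omega$ \emph{spreads} if, after enlarging $\Omega$, it is the pull-back of an abelian scheme with a class over a smooth $\f$-variety $Z$.
\end{defn}

\begin{lem}\label{spread}
{\rm(i)} If $(A,s)$ spreads and $f\in\Hom^0(A,A')$, then $(A',s\circ f^*)$ spreads.

{\rm(ii)} If $(A,s)$ spreads, then for any polarization and level structure on $A$ one can take $Z$ proper over $\A$.

{\rm(iii)} Let $(A,s)$ be given over a perfect ring, with $A$ polarized, and let $\gp'\subset\gp$ be primes. If the geometric fibre at $\gp'$ spreads, then so does the one at $\gp$.
\end{lem}
\begin{proof}
We may assume that $\Spec\Omega$ dominates $Z$, and we may enlarge $\f(Z)$ inside $\Omega$. This gives (i), and also a map $Z\to\A$. Compactify it over $\A$ and take a smooth alteration \cite{dJ1}. The classes extend by normality and by fact \ref{dieu}(d), which gives (ii). For (iii) choose a valuation ring of $\Omega$ that realizes the specialization. By (ii) the point of $Z$ extends to this ring. The two classes over the ring agree because they agree over $\Omega$.
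\end{proof}

\subsection{Deforming the Frobenius}
Let $R$ be a perfect $\f$-algebra that is $t$-adically complete. Let $A/R$ be a polarized abelian scheme with isocrystal $(N,\phi)$. We write $g\equiv1\pmod{[t]}$ if $(g-1)N\subset[t]N$. For such $g$, Dwork's product
$$\theta=\prod_{n\geq0}\phi^ng\phi^{-n}=\lim_n\,(g\phi)^n\phi^{-n}$$
converges over $A_{cris}(R/t)[\frac1p]$, and it satisfies $g\phi\theta=\theta\phi$.

\begin{lem}\label{star}
Let $g\in\Sp(N)$ with $g\equiv1\pmod{[t]}$, and suppose that $g\phi$ has a Dieudonn\'e lattice. Then there is a polarized abelian scheme $g*A$ over $R$ with isocrystal $(N,g\phi)$, together with a quasi-isogeny to $A$ over $R/t$ that induces $\theta$. It is unique up to isogeny and compatible with base change, and $g'*(g*A)=(g'g)*A$. A class $s$ on $A$ with $s_p$ fixed by $g$ induces a class on $g*A$.

If a polarized abelian scheme over $k[[t]]$ has Frobenius $g(t)\phi_0$ for the lift $t\mapsto t^p$, with $g$ symplectic and $g(0)=1$, then its pull-back to such an $R$ is $g([t])*A_0$.
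\end{lem}
\begin{proof}
By fact \ref{dieu}(a) the lattice gives a $p$-divisible group $X$ over $R$, and $\theta$ gives a quasi-isogeny from $X$ to $A[p^\infty]$ over $R/t$. Modify $A$ over $R/t$ by this quasi-isogeny and apply the Serre--Tate theorem. Since $\theta$ is symplectic, a multiple of the polarization lifts. The resulting map $\Spf R\to\A$ extends to $\Spec R$. The compatibilities follow from the limit formula for $\theta$, and the $\ell$-adic classes lift uniquely from $R/t$. In the last assertion $\theta$ is the horizontal trivialization, which is the isomorphism given by the crystal structure.
\end{proof}

\subsection{Structures}
A \emph{structure} $x$ over $E$ consists of:
\begin{itemize}
\item a polarized abelian variety $A_x$ over $\f$ with an action of $E$, on which the Rosati involution $*$ is complex conjugation; we put $H=h^1(A_x)$;
\item a semisimple $E^+$-Lie subalgebra $\fg$, in the category $\Mot$, of the skew part of the internal $\End_E(H)$.
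\end{itemize}
Let $(N_x,\phi_x)$ be the isocrystal of $A_x$. Let $G_x\subset\Sp(N_x)$ be the connected $L$-group whose Lie algebra is the crystalline realization of $\fg$. It is normalized by $\phi_x$. An \emph{invariant} of $x$ is a morphism $H^{\otimes_E2r}\to E(-r)$ of $E$-motives that is killed by $\fg$. Its trace to $\q$ is a class on $A_x$.

A \emph{test ring} is a complete rank one valuation ring $V$ over $\f$ with algebraically closed fraction field $\Omega$. We choose a coefficient field $\kappa\subset V$. The letter $\varpi$ denotes a non-zero non-unit of $V$, which we freely replace by a root.

A \emph{deformation} of $x$ is an element $g\in G_x(L_V)$ such that $g\equiv1\pmod{[\varpi]}$ and the slopes of $g\phi_x$ over $\Omega$ lie in $[0,1]$. Apply lemma \ref{loop} for $\GL(N_x)$ to a Dieudonn\'e lattice over $\Omega$. Since $W(V)=L_V\cap W(\Omega)$, we find that $g\phi_x$ has a Dieudonn\'e lattice over $V$ of the form
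\begin{equation}\label{lattice}
e\Lambda_0,\qquad e\equiv1\pmod{[\varpi]},\quad\Lambda_0\text{ a lattice over }W(\kappa).
\end{equation}
So $g*A_x$ is defined. We call $x$ \emph{algebraizable} if the generic fibre of $(g*A_x,s)$ spreads for every deformation $g$ and every invariant $s$. The next two sections prove:

\begin{thm}\label{core}
Every structure is algebraizable.
\end{thm}

Scalars can be extended from $E$ to a larger field $E'$. By lemma \ref{spread}(i), $x$ is algebraizable if $x\otimes E'$ is. We call $x$ \emph{split} if $\fg$ has a Cartan subalgebra $\ft$ that is a trivial motive, and $H$ is a sum of rank one $E$-motives stable under $\ft$. Then $\fg\otimes_{E^+}E$ is the sum of $\ft\otimes_{E^+}E$ and of rank one motives $\fg_\beta$, where $\beta$ runs through a root system $\Phi$. Moreover $G_x$ is a product of Weil restrictions of split groups.

Every structure becomes split over some $E'$. Indeed, $\Hom(\one,\fg)\otimes\q_\ell$ is the centralizer of the Frobenius torus, so $\Hom(\one,\fg)$ contains a Cartan subalgebra. Its elements are skew endomorphisms, so their eigenvalues lie in a CM field. Finally, abelian varieties over $\f$ have complex multiplication.

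\subsection{Transport}
Let $y$ be a structure and $s$ an invariant. Suppose that we are given:
\begin{itemize}
\item[(T.1)] a perfect $\f$-domain $\O$ with a real valuation $v_y\geq0$, and a non-zero $z\in\O$ with $v_y(z)>0$;
\item[(T.2)] a polarized abelian scheme with a class $(A,s)$ over $\O$, with isocrystal $(N_y\otimes L_\O,b\phi_y)$ where $b\in G_y(L_\O)$ and $b\equiv1\pmod{[z]}$, such that $(A,s)$ becomes $(b*A_y,s)$ over the completion of $\O$;
\item[(T.3)] a test ring $V$, a homomorphism $\iota:\O[\frac1z]\to V$, and an integer $a\geq0$. We put $t=\varpi/z^a$ and $R_0=(\O\otimes_\f V)[t^{1/p^\infty}]$, and we extend $\iota$ to a $V$-linear map $R_0\to V$;
\item[(T.4)] an element $g\in G_y(L_{R_0})$ with $g\equiv1\pmod{[t]}$, such that $gb\phi_y$ has a Dieudonn\'e lattice over $R_0$.
\end{itemize}

\begin{lem}\label{transport}
If $y$ is algebraizable, then the generic fibre of $(\iota(g)*\iota^*A,s)$ spreads.
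\end{lem}
\begin{proof}
Let $R$ be the $t$-adic completion of $R_0$, and consider $g*A$ over $R$. For $\rho\geq0$ let $w_\rho$ be the tensor product of $\rho v_y$ with the valuation $v$ of $V$. It is a valuation on $\O[\frac1z]\otimes V$, since its graded ring is a tensor product of domains over $\f$. Fix $\rho>0$ with $w_\rho(t)>0$. Then $w_\rho$ defines a test ring $V'$ and a map $R\to V'$. Over $V'$ we have $g*A=(gb)*A_y$, and $gb$ is a deformation of $y$. So the generic fibre over $V'$ spreads. By lemma \ref{spread}(iii) it suffices to show that $\ker(R\to V')\subset\ker(R\to V)$.

Let $f=\lim f_n$, with $f_n\in R_0$, have non-zero image in $V$. Then $w_0(f_n)\leq v(\iota f_n)$ is bounded. As $w_0(t)>0$, the initial form of $f_n$ in $\O[\frac1z]\otimes\gr V$ is independent of $n$ for large $n$. The number $w_\rho(f_n)$ is at most the value of $w_\rho$ on this initial form. It is therefore bounded, and $f$ is non-zero in $V'$.
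\end{proof}

\section{Curves towards the Basic Locus}\label{curves}

\subsection{Tensor powers}
Let $C$ be a smooth connected curve over $\f$. An object of the tensor category $\Fam(C)$ consists of a lisse $\ell$-adic sheaf for every $\ell\neq p$, an $F$-isocrystal, and, at each closed point, a motive whose realizations are the fibres of these. Morphisms respect all the data. Abelian schemes up to isogeny form a full subcategory. Indeed, a morphism is invariant under the arithmetic fundamental group over some finite field. So it lies in $\Hom\otimes\q_\ell$ by the theorem of Zarhin and Mori \cite[XII]{MB}, and it is rational because it is so at a closed point.

We use the following result of \cite[\S1.3 and Appendix A]{KMS}. Let $\mathcal S$ be the normalization of an integral Siegel moduli scheme in a Shimura variety of Hodge type. Then the defining Hodge tensors give morphisms of lisse sheaves and of $F$-isocrystals on the special fibre of $\mathcal S$, whose fibres are the specializations of the tensors at arbitrary lifts. By fact \ref{motives}(c) their pull-backs to a curve are morphisms in $\Fam$.

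\begin{lem}\label{tensor}
Let $B\to C$ be a polarized abelian scheme with a compatible action of $E$, and let $\P=H^1(B)$ have rank $n$ over $E$. Suppose that its generic slopes at each $v$ lie in $d_v^{-1}\z$. After passing to a finite cover of $C$ the following hold in $\Fam(C)$.
\begin{itemize}
\item[(i)] $\det_E\P$ is constant.
\item[(ii)] Let $\chi$ be a rank one $E$-motive of weight $1-m$ such that the generic slopes of $\P^{\otimes_Em}\otimes_E\chi$ lie in $[0,1]$. Then this object is the $H^1$ of an abelian scheme.
\end{itemize}
\end{lem}
\begin{proof}
Put $k_1=\f(C)^{ac}$. For $v\in\Sigma$ let $a_1/d_v\leq\dots\leq a_n/d_v$ be the slopes of $B_{k_1}$ at $v$. Choose sets $\Phi_i$ of $a_i$ embeddings of $E_v$. As $v$ varies, these determine $n$ CM types. By the Dieudonn\'e--Manin classification, $B_{k_1}[v^\infty]$ is $E_v$-linearly isogenous to the product of the $v$-divisible groups of the reductions of abelian varieties of these types. Use their lifts at $v$ and the dual lifts at $\bar v$. The Serre--Tate theorem gives a polarized lift $\tilde B$ of $B_{k_1}$, up to isogeny, over a finite extension of $W(k_1)$. Its Hodge number $h^{1,0}$ at an embedding $\tau$ is the number of $i$ with $\tau\in\Phi_i$.

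For (ii) put $c=d_v\slo_v\chi$. By assumption $0\leq ma_1+c$ and $ma_n+c\leq d_v$. So there are disjoint sets $J_0,\dots,J_m$ of embeddings of $E_v$ with $|J_0|=ma_1+c$ and $|J_j|=a_n-a_1$ for $j\geq1$. For each $j\geq1$ choose nested sets $\Phi_{j,1}\subset\dots\subset\Phi_{j,n}$ with $\Phi_{j,n}-\Phi_{j,1}=J_j$, and let $\tilde B_j$ be the corresponding lift. Let $\tilde\chi$ be the rank one CM Hodge structure of weight $1-m$ whose type at $v$ is $1_{J_0}-\sum_j1_{\Phi_{j,1}}$. Its reduction has the slopes of $\chi$, so it is $\chi$. Since the $J_j$ are disjoint, the polarizable Hodge structure
$$H^1(\tilde B_1)\otimes_E\dots\otimes_EH^1(\tilde B_m)\otimes_E\tilde\chi$$
has types $(1,0)$ and $(0,1)$. So it is isomorphic to $H^1(\tilde A)$ for an abelian variety $\tilde A$. By the criterion of N\'eron--Ogg--Shafarevich, $\tilde A$ has potentially good reduction $A$ over $k_1$.

The isomorphism is a Hodge tensor on the product of all the abelian varieties involved. The reduction of this product is a $k_1$-point of the model $\mathcal S$ for its Mumford--Tate group. So the isomorphism holds on an open subset of a finite cover of $C$. By the same criterion $A$ extends over the whole cover. Since $\mathcal S$ is finite over the Siegel scheme, the map to $\mathcal S$ extends too. This proves (ii). For (i) apply the same argument to $\det_EH^1(\tilde B)$, which is a CM Hodge structure.
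\end{proof}

\subsection{Hecke orbits}

\begin{lem}\label{hecke}
Let $B_0$ be a polarized abelian variety over $\f$ with a compatible action of $E$, of rank $n$ over $E$. Assume that $n=2$, or that the slopes $0$ and $1$ do not both occur at every $v$. Then there is a family $B$ of such varieties over a smooth curve $C$, with points $x$ and $y$, such that $B_x$ is isogenous to $B_0$, the generic slopes are those of $B_0$, and a power of the Frobenius of $B_y$ lies in $E$.
\end{lem}
\begin{proof}
We may assume that $\O_E$ acts. Choose a large prime $\ell$ that splits in $E$. In the moduli scheme of such varieties let $O$ be the closure of the orbit of $B_0$ under the Hecke correspondences of $\SU(\q_\ell)\cong\prod\SL_n(\q_\ell)$. If a point has a finite orbit, then the $\SU(\q_\ell)$-conjugacy class of a power of its Frobenius is bounded. That power then lies in $E$. We claim that $O$ contains such a point.

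Suppose that $O$ is proper. The Ekedahl--Oort type is constant on a minimal non-empty closed Hecke stable subset. By fact \ref{hasse} the ample bundle $\omega$ is torsion there, so the subset is finite.

If $O$ is not proper, some point degenerates to a semi-abelian variety whose toric part has an action of $\O_E$. Then $B_0$ has both slopes $0$ and $1$ at every $v$. So $n=2$, $B_0$ is ordinary, and all degenerations are purely toric. The classical Hasse invariant does not vanish at purely toric points of the minimal compactification. As $\dim O>0$, it has a zero on $O$. The orbit closure of this zero is proper, and the claim follows.

Take a component of $O$ through a point $y$ with finite orbit. Points of the orbit of $B_0$ are dense in it. Join one of them to $y$ by an irreducible curve in that component, and normalize.
\end{proof}

\subsection{Moving a structure}
Let $x$ be split. For each place $v|p$ of $E$ define a rational coweight $\nu_v$ by $\langle\beta,\nu_v\rangle=\slo_v\fg_\beta$. We call $x$ \emph{basic} if all $\nu_v$ vanish. Write $H$ as a sum of irreducible $\fg\otimes E$-modules, each generated by a rank one motive of highest weight. In such a summand the weight $\eta$ has slope $c+\langle\eta,\nu_v\rangle$, where $c\in[0,1]$ is the mean slope of the summand at $v$. The \emph{type} of $x$ consists of $\Phi$, the set of highest weights, and the set of mean slopes. Extension of scalars changes neither the type nor the set of the $\nu_v$.

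\begin{prop}\label{move}
For each type there is a $\delta>0$ with the following property. Let $x$ be a split structure of that type, and let $\Psi\subset\Phi$ be a closed subsystem of type $A_{n-1}$. Assume that $n=2$, or that $\|\nu_v\|<\delta$ for all $v$. Then there is a structure $y$ such that:
\begin{itemize}
\item[(i)] after extension of scalars, $y$ is split of the same type, and its coweights are the orthogonal projections of the $\nu_v$ to $\Psi^\perp$;
\item[(ii)] if $y$ is algebraizable, then so is $x$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: the standard representation.} Let $\beta_1,\dots,\beta_{n-1}$ be simple roots of $\Psi$, and let $\gs\subset\fg$ be the $E^+$-subalgebra belonging to $\Psi$. Put $P=\bigoplus P_i$, where $P_1$ has rank one and weight $1$, and $P_{i+1}=P_i\otimes\fg_{\beta_i}^{-1}$. The slopes of $\fg$ lie in $[-1,1]$. So we can choose $P_1$ such that the slopes of $P$ lie in $[0,1]$, and then $P=h^1(B_0)$ for an abelian variety $B_0$.

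The identifications $\fg_{\beta_i}=\Hom(P_{i+1},P_i)$ extend to an isomorphism $\gs\otimes E\cong\mathfrak{sl}(P)$. The hermitian form $\tr_P(ab^*)$ on $\fg_{\beta_i}$ is a positive multiple of $\tr_H(ab^*)$, so it is positive by fact \ref{motives}(b). These forms and a polarization of $P_1$ give positive forms on all the $P_i$. They polarize $B_0$, and $\gs\cong\mathfrak{su}(P)$.

As an $\gs$-module, $H$ is a sum of modules $S_\mu P\otimes\chi$. Here $S_\mu$ is the Schur functor of a partition of some $m$ into fewer than $n$ parts, and $\chi$ has rank one. We claim that the slopes of $P^{\otimes m}\otimes\chi$ lie in $[0,1]$. If $n=2$, its extreme slopes are those of $S_\mu P\otimes\chi$. In general $m$ is bounded in terms of the type, and the slopes at $v$ differ by $O(\|\nu_v\|)$ from the mean slope $c$ of the summand of $H$ that contains $S_\mu P\otimes\chi$. This proves the claim if $0<c<1$ and $\delta$ is small. If $c\in\{0,1\}$, that summand is isoclinal at $v$. Then $m=0$ or $P$ is isoclinal at $v$, and the claim holds again.

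\emph{Step 2: the curve.} For small $\delta$ lemma \ref{hecke} applies to $B_0$. Let $B\to C$ be the resulting family, with its points $x$ and $y$, and put $\P=H^1(B)$. We may assume that the two points differ. By lemma \ref{tensor}(i) we may assume that $\det\P\cong\det P$, by an isomorphism which is the identity at $x$. The isometries $P\to\P$ of determinant one form a torsor under $\SU(P)$, in every realization and, in $\Mot$, at every closed point. Twisting by this torsor is a tensor functor $\Theta$ from $\gs$-modules in $\Mot$ to $\Fam(C)$.

By step 1 and lemma \ref{tensor}(ii), $\Theta(H)=\bigoplus S_\mu\P\otimes\chi$ is the $H^1$ of an abelian scheme $A$, after a further finite cover. The twist of the polarization of $A_x$ is a symmetric homomorphism that is ample at $x$, so it is a polarization. The fibres at $y$ of $A$ and of $\Theta(\fg)$ form a structure, which we also call $y$. Every invariant $s$ of $x$ gives a class $\Theta(s)$ on $A$ and an invariant of $y$.

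After extension of scalars, $\P_y$ is an orthogonal sum of $n$ copies of one rank one motive. So passing from $x$ to $y$ replaces the slopes of the $P_i$ by their mean. This is the projection to $\Psi^\perp$. The mean slope of each summand of $\Theta(H)$ is constant on $C$. This proves (i).

\emph{Step 3: trivializations.} Shrink $C$ around $x$ and $y$ so that it has an \'etale coordinate $z$ vanishing only at $y$. Lift $C$ to $W(\f)$, and lift Frobenius by $z\mapsto z^p$. After shrinking again, the $v$-parts of the crystal of $B$ are free. Choose bases for $v\in\Sigma$ and the dual bases at $\bar v$. This trivializes the crystalline $\SU(P)$-torsor, and we normalize the trivialization at $x$. Thus $N_y=N_x$ and $G_y=G_x$. The Frobenius $\phi_C$ of $A$ lies in $\SU(P)\phi_x$. It equals $\phi_x$ at $x$ and is congruent to $\phi_y$ modulo $z$.

Let $\O_x$ and $\O_y$ be valuation rings of $\f(C)^{ac}$ over the two points. Put $\O=\O_x\cap\O_y$, so that $\O[\frac1z]=\O_x$. By lemma \ref{star}, conditions (T.1) and (T.2) hold.

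The crystalline realization of $\SU(P)$ is a product of groups $\SL_n$ over finite extensions of $L$. By fact \ref{dieu}(c) there is a point $h_\infty$ of this group over $L_{\O_x}$ with $h_\infty(x)=1$ and $h_\infty\phi_Ch_\infty^{-1}=\phi_x$. By lemma \ref{loop} it is a product of elementary matrices and an integral matrix. The latter is again such a product, because $\O_x$ is local. Truncate the Teichm\"uller expansions of the entries of the elementary matrices, and correct the value at $x$ by a constant. We obtain elements $h$ such that $h(x)=1$, the entries of $h^{\pm1}$ lie in $L_\O[1/[z]]$, and
$$h\phi_Ch^{-1}=\varepsilon\phi_x,$$
where $\varepsilon$ is as close to $1$ as we like in the $p$-adic topology over $\O_x$.

\emph{Step 4: proof of (ii).} Let $g$ be a deformation of $x$, with a lattice $e\Lambda_0$ as in \eqref{lattice}. If $\varepsilon$ is close to $1$, then $e\Lambda_0$ is also a Dieudonn\'e lattice for $g\varepsilon\phi_x$ over $\O_x\otimes V$. Put $g'=h^{-1}gh$. For large $a$, both $g'$ and $h^{-1}eh$ have entries in $L_{R_0}$ and are congruent to $1$ modulo $[t]$. Since $g'\phi_C=h^{-1}(g\varepsilon\phi_x)h$, the lattice
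$$h^{-1}e\Lambda_0=(h^{-1}eh)\,h^{-1}\Lambda_0$$
is a Dieudonn\'e lattice for $g'\phi_C$ over $R_0[\frac1z]$.

The lattice $h^{-1}\Lambda_0$ is defined on an open subset of the perfection of a smooth curve over $\kappa$. It extends across $z=0$, because the Witt vector Grassmannian is ind-projective \cite{BS}. So $h^{-1}e\Lambda_0$ extends over $R_0$. The extension is a Dieudonn\'e lattice, since $W(R_0)=L_{R_0}\cap W(R_0[\frac1z])$. Now apply lemma \ref{transport} to $g'$, with $\iota$ the evaluation at $x$. As $\iota(g')=g$, we obtain (ii).
\end{proof}

\begin{cor}\label{reduce}
It suffices to prove theorem \ref{core} for basic split structures.
\end{cor}
\begin{proof}
The product of the projections to the hyperplanes $\beta^\perp$, over the simple roots $\beta$, has norm less than one. So finitely many moves with $n=2$ make all $\|\nu_v\|$ smaller than $\delta$. Next, $\Phi$ contains mutually orthogonal closed subsystems of type $A$ whose ranks add up to the rank of $\Phi$. For $A_n$ take $\Phi$ itself, for $E_6$ take $3A_2$, and for $D_{2j+1}$ take $A_3+(2j-2)A_1$. For the other types take orthogonal roots. The moves along these subsystems do not increase the norms, and they end with all $\nu_v=0$.
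\end{proof}

\section{Basic Structures}\label{basic}

Let $x$ be split and basic, and drop the index $x$ from $N$, $\phi$ and $G$. The motive $\fg$ is trivial. So it is the Lie algebra of a semisimple $\q$-subgroup $I$ of the unitary group of $\End^0(A_x)$, and $G=I_L$. The group $I(\mathbb R)$ is compact, and $I_{\q_p}$ is a product of Weil restrictions of split groups. Conjugation by $\phi$ is the usual Frobenius $\sigma$ of $I(L)$. The slope decomposition $N=\bigoplus N_c$ is stable under $G$, and ``graded'' refers to it. We fix a deformation $g\in G(L_V)$ and an invariant $s$.

\subsection{Choice of lattice}

\begin{lem}\label{parahoric}
There is a graded lattice $\Lambda\subset N$, stable under an Iwahori subgroup of $G$, such that $u\Lambda$ is a Dieudonn\'e lattice for $g\phi$, for some $u\in G(L_V)$ that is congruent modulo $[\varpi]$ to an element $u_0\in G(L_\kappa)$.
\end{lem}
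\begin{proof}
Over $\Omega$ the element $g$ is $\sigma$-conjugate to an element $w\in G(L)$ that normalizes a split torus \cite[Corollary 7.2.2]{GHKR}. By lemma \ref{loop} it suffices to find an Iwahori stable Dieudonn\'e lattice for $w\phi$.

Choose an $\O_{E^+}$-lattice in $N_c$ that is stable under the Chevalley group scheme, and let $v_1$ be the associated valuation. Put $v_0(n)=\inf_{j\in\z}(v_1(\phi^jn)-jc)$. This valuation is invariant under the Chevalley group scheme and split by the weight spaces, and $v_0(\phi n)=v_0(n)+c$. For a point $q$ of the apartment let $v_q$ be the split valuation that equals $v_0+\langle\eta,q\rangle$ on the weight space of $\eta$. It is invariant under the parahoric subgroup of $q$, and $v_{w\sigma(q)}(w\phi n)=v_q(n)+c$.

Choose $q$ with $w\sigma(q)=q+\nu$, where $\nu$ is fixed by the linear part of $w\sigma$. The sum of the weight spaces of $N_c$ with $\langle\eta,\nu\rangle=c'$ is stable under $w\phi$, and there $w\phi$ raises $v_q$ by exactly $c-c'$. So $c-c'$ is a slope of $w\phi$, and it lies in $[0,1]$. Take $\Lambda=\{v_q\geq0\}$.
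\end{proof}

\subsection{A formal scheme}
Write $I_m(S)=\mathsf V^mW(S)$. Let $\G$ be the group scheme over $\f$ of graded automorphisms of $\Lambda\otimes W(S)$, and let $\G^m$ be its congruence subgroup of level $I_m$. Let $\X$ be the scheme of graded display structures $U=(Q,F_1)$ on $\Lambda\otimes W(S)$ whose graded pieces have the same dimensions as those of $A_x[p^\infty]$. The group $\G$ acts in two ways:
$$h\circ U=(Q,hF_1),\qquad h\cdot U=(hQ,hF_1h^{-1}).$$
The first action makes $\X$ a torsor over a product of Grassmannians; we write its quotients on the left. The quotient $[\X/\G]$ by the second action is a stack of displays. Over a perfect ring, $U$ is determined by its Frobenius $F$. Let $\X_G\subset\X$ be the reduced closed subscheme where $F\in G\phi$.

The stabilizer of $\Lambda$ in $G(L)$ contains a parahoric subgroup of finite index. Let $K\subset\G$ be the image of its positive loop group. It is reduced and connected, so both of its actions preserve $\X_G$. Put $\gk=\Lie G\cap\End\Lambda$. For $m\geq2$ the groups $K^m=\exp(\gk\otimes I_m)$ are normal in $K$ and are infinite-dimensional affine spaces. The quotients $K/K^m$ are smooth algebraic groups.

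Let $\M$ be the product of the Rapoport--Zink spaces over $\f$ of the isoclinal factors of $A_x[p^\infty]$, see \cite{RZ1}. Put
$$T=\M\times_{[\X/\G]}[\X_G/K].$$
This is closed in a bundle $\B=\lim\B_m$ over $\M$, where $\B_m$ has fibre $\G/K\G^m$. A geometric point of $T$ is a coset $uK$, with $u$ a graded automorphism of $N$, such that $u\Lambda$ is a Dieudonn\'e lattice for $\phi$ and $u^{-1}\phi u\in G\phi$. Let $T_0$ be the reduced closed subscheme over $\M_{red}$ where $u\in G$. Let $\gT$ be the completion of $T$ along $T_0$.

\begin{prop}\label{formal}
The scheme $T_0$ is finite over $\M_{red}$. The formal scheme $\gT$ is locally formally of finite type over $\f$, and formally \'etale over $[\X_G/K]$.
\end{prop}
\begin{proof}
Every isoclinal group is formal or unipotent. So $\M\to[\X/\G]$ is formally \'etale by fact \ref{dieu}(b), and this gives the last assertion.

By lemma \ref{loop}, $K\backslash\X_G$ satisfies the valuative criterion over $\f$, and $T_0$ satisfies it over $\M_{red}$. Both are covered, locally on the base, by finitely many subvarieties of Bruhat cells. The covering maps are given by matrices over $W(S)[\frac1p]\cap W(S^{perf})$, with $S$ reduced of finite type, so they are defined over some $S^{1/p^j}$. By lemma \ref{finite} there is an $m_0$ such that $T_0\to\B_{m_0}$ and $K\backslash\X_G\to K\G^{m_0}\backslash\X$ are closed immersions, the first one over any given quasi-compact open set. Thus $T_0\to\M_{red}$ is proper with finite fibres. Moreover, over any ring,
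\begin{equation}\label{rigid}
U\in\X_G,\quad h\in\G^{m_0},\quad h\circ U\in\X_G\quad\Longrightarrow\quad h\in K.
\end{equation}

We show that $\Omega_{T/\B_{m'}}$ vanishes along $T_0$ for large $m'$. Then the conormal sheaf of $T_0$ in $\B_{m'}$ surjects onto its conormal sheaf in $T$. So $\gT$ is closed in the completion of $\B_{m'}$, and the proposition follows.

Work over a ring $S$ \'etale over $T_0$, on which the display is given by $U\in\X_G(S)$. Let $\ga$ be an $S$-module, regarded as an ideal of square zero in $S\oplus\ga$. A tangent vector to $T/\M$ is represented by $1+\xi\in\G$, with $\xi\in\End\Lambda\otimes W(\ga)$ and $(1+\xi)\cdot U\in\X_G$. It is zero if $\xi$ lies in $\gk(\ga):=\{\xi\mid1+\xi\in K\}$. For fixed $m$ the images of $\Lie K\G^{m'}$ in $\Lie\G/\G^m$ decrease to the image of $\Lie K$. So if $m'$ is large, every vector tangent to $T/\B_{m'}$ has a representative with entries in $I_m(\ga)$.

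For $\xi$ with entries in $I_1(\ga)$ we have $(1+\xi)\cdot U=(1+\xi-\Delta\xi)\circ U$, where
$$\Delta(\mathsf V(a)\gamma)=a\,F^\sharp(1\otimes\gamma)V^\sharp$$
and $F^\sharp$, $V^\sharp$ are the linearized operators of the display. The operator $\Delta$ lowers the index of $I_m$ by one. Let $j$ be the rank of $\Lambda$. On each graded piece, the $j$-th iterate of $F^\sharp$ or of $V^\sharp$ vanishes modulo $I_1(S)$, because the piece is isoclinal along $T_0$. As $I_1(S)W(\ga)=0$, we get $\Delta^j=0$.

If $\xi\in\gk(\ga)$ has entries in $I_{m_0+1}$, then \eqref{rigid} gives $\xi-\Delta\xi\in\gk(\ga)$, so $\Delta\xi\in\gk(\ga)$. Now let $\xi$ represent a tangent vector and have entries in $I_{m_0+j+1}$. By \eqref{rigid}, $\xi'=\xi-\Delta\xi$ lies in $\gk(\ga)$. Hence so does $\xi=\sum_{i<j}\Delta^i\xi'$.
\end{proof}

The Serre--Tate theorem gives an abelian scheme $A$ over $\gT$. A multiple of the polarization is integral on $\Lambda$ and fixed by $K$, so it lifts to $A$. In the same way $s$ defines a class on $A$, whose component $s_p$ is a form on the display.

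The group $I(\q_p)$ acts properly on $\gT$, and the translates of a quasi-compact open set cover $\gT$ by \cite{RZ2}. A small $p$-arithmetic congruence subgroup $\Gamma\subset I(\q)$ is discrete and cocompact in $I(\q_p)$, since $I(\mathbb R)$ is compact. As in \cite[Chapter 6]{RZ1}, the quotient $\gZ=\Gamma\backslash\gT$ is a noetherian formal scheme, and its reduced scheme is proper. The pair $(A,s)$ descends to $\gZ$, together with a level structure.

Our deformation is a $V$-point of $\gZ$. Indeed, with $u$ as in lemma \ref{parahoric}, the points $u^{-1}g\phi u$ and $u_0^{-1}\phi u_0$ of $\X_G(V)$ have normal decompositions that are congruent modulo $[\varpi]$. So they agree over $V/\varpi$. The second comes from $u_0\in T_0(\kappa)$, so the first lifts to $\Spf V\to\gT$. The resulting quasi-isogeny over $V/\varpi$ and Dwork's $\theta$ are both graded, and they agree over $\kappa$. They are equal, since endomorphisms of a constant isoclinal group over $V/\varpi$ are constant. So $A$ pulls back to $g*A_x$.

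\subsection{Strata}
By points of a formal scheme we mean points of $\Spec R$, for its affine open sets $\Spf R$. These rings are excellent, so normalizations and irreducible components are available as in \cite{Co}.

The scheme $X_m=K^m\backslash\X_G$ is of finite type, and the second action of $K$ on it factors through $K/K^{m+1}$. Let $\Gr_a$ be the perfect projective scheme of lattices between $p^a\Lambda$ and $\Lambda$ \cite{BS}. A \emph{stratum} is an irreducible closed $K$-stable subset $Y\subset X_m\times\Gr_a^n$, with $n\geq0$ and $m\geq a+2$, at whose points $(F,M_1,\dots,M_n)$ all $M_i$ are Dieudonn\'e lattices for $F$. We freely increase $a$ and $m$, replacing $Y$ by its preimage.

By fact \ref{dieu}(a) such lattices correspond to subgroup schemes of $A[p^a]$. So $Y$ defines a reduced closed formal subscheme $\gZ_Y$ of the scheme of $n$-tuples of subgroups, which is projective over $\gZ$. It carries abelian schemes $A_0=A$ and $A_1,\dots,A_n$, the quotients by the subgroups. A \emph{sheet} of $Y$ is a normal connected formal scheme $\gY$ that is finite and surjective over a component of $\gZ_Y$. We put $\L=\bigotimes_i\omega(A_i)$.

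\begin{lem}\label{sheet}
{\rm(i)} The local rings of $\gZ_Y$ are equidimensional, and the preimage of a proper closed $K$-stable subset of $Y$ contains no component of $\gZ_Y$.

{\rm(ii)} If the generic Newton polygon on $Y$ is that of $A_x$, then every sheet is a proper variety. Otherwise every sheet has dimension at least two.

{\rm(iii)} The map from a sheet to the product of the moduli schemes of $A_0,\dots,A_n$ is finite on completed local rings.
\end{lem}
\begin{proof}
By proposition \ref{formal}, the natural $K/K^{m+1}$-torsor over $\gT$ is formally smooth over $X_m$. So, up to universal homeomorphism, the completed local rings of its pull-back to $\gZ_Y$ are power series rings over those of $Y$. This gives (i). It also shows that $\dim\gZ_Y-\dim Y$, at a closed point, depends only on $m$ and on the image of the point in $\gZ$. Let $F_0$ be the Frobenius at that point. Comparing $Y$ with the closure of the orbit of $F_0$ in $X_m$ gives
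$$\dim\gZ_Y\geq\dim Y-\dim K\cdot F_0.$$
Let $F=b\phi$ be a geometric generic point of $Y$. Since $Y$ is connected and $F_0=u^{-1}\phi u$ with $u\in G$, the Kottwitz invariant of $b$ is trivial. If $F$ and $\phi$ have different Newton polygons, lemma \ref{orbit} shows that the right hand side is at least two.

We claim that an arc in $\gT$ with constant Newton polygon lies in $T_0$. Pass to a test ring $V$. The graded pieces are isoclinal, so they are isogenous to constant groups by fact \ref{dieu}(c). As above, the given quasi-isogeny then lifts to $V$. It is an element $u\in\GL(N)(L_V)$ with $u^{-1}\phi u\in G\phi$, and it lies in $G$ at the closed point. Let $D$ be the space of $G$-invariants in a tensor construction on $N$. The restriction of $u$ to $D$ is a morphism of constant isocrystals, so it is constant, and hence it is the inclusion. Since $G$ is reductive, $u\in G(L_V)$. This proves the claim.

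Arcs are dense in the spectra of the completed local rings. So in the first case of (ii) a sheet lies over $\Gamma\backslash T_0$, which is proper. If $A_0,\dots,A_n$ are constant along an arc, then the arc lies over $T_0$, and the quasi-isogeny and the subgroups are constant. As $T_0$ is finite over $\M$, the arc is constant. This gives (iii).
\end{proof}

\subsection{Counting sections}

\begin{prop}\label{growth}
If $\gY$ is a sheet of dimension $d$, then there is a constant $C$ with $h^0(\gY,\L^j)\leq C(1+j)^d$ for all $j\geq0$.
\end{prop}
\begin{proof}
We first note a consequence of the assertion when $d\geq1$. The domain $H^0(\gY,\O)$ is finite-dimensional, so it is $\f$. The map to the moduli schemes is not constant by lemma \ref{sheet}(iii), and $\L$ is ample on them. It follows that $H^0(\gY,\L^j)=0$ for $j<0$.

We use induction on $d$, for all strata at once. The assertion holds for proper varieties. By lemma \ref{sheet}(ii) we may therefore assume that the generic Newton polygon is not that of $A_x$, and that $d\geq2$.

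We may also assume that $A_n[p^\infty]$ is generically minimal. To see this, choose a minimal Dieudonn\'e lattice in $\Lambda$ at a geometric generic point of $Y$, and let $Y'\subset Y\times\Gr_a$ be the closure of the resulting point. The minimal lattices form one orbit under the automorphisms of the isocrystal, so only finitely many lie in $\Gr_a$. Hence $Y'$ is generically finite over $Y$. It is $K$-stable because $K$ is connected. So some sheet $\gY'$ of $Y'$ has dimension $d$ and dominates $\gY$. A power of the new factor of $\L$ has a non-zero section, so the bound for $\gY'$ implies the bound for $\gY$.

For each $i$ take the Hasse invariant of the generic Ekedahl--Oort type of $A_i$. A product of powers of these is a non-zero section $h$ of some $\L^l$ with $l>0$. At a closed point the Newton polygon is that of $A_x$. By fact \ref{hasse}(c) the type of $A_n$ there is not the generic one, so $h$ vanishes. Thus the divisor $\sum m_iD_i$ of $h$ is not empty. Its support is the preimage of a proper closed $K$-stable subset of $Y$. By lemma \ref{sheet}(i) the normalization $D_i'$ of $D_i$ is a sheet of a component of this subset. It has dimension $d-1\geq1$.

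Let $e$ be a common multiple of the $m_i$. Filter $H^0(\gY,\L^j)$ by the subspaces
$$\mathrm{Fil}^b=\{f\mid\ord_{D_i}f\geq bm_i/e\text{ for all }i\},\qquad b=0,1,2,\dots$$
Their intersection is zero. For each $i$ choose, if there is one, an $f_i\in\mathrm{Fil}^b$ whose order along $D_i$ is exactly $bm_i/e$. For $f\in\mathrm{Fil}^b$ the section $ff_i^{e-1}/h^b$ is regular, since $\gY$ is normal. Its restrictions to the $D_i'$ define an injection
$$\mathrm{Fil}^b/\mathrm{Fil}^{b+1}\hookrightarrow\bigoplus_iH^0(D_i',\L^{ej-bl}).$$
By induction the target has dimension $O((1+j)^{d-1})$, and it is zero if $bl>ej$. Summing over $b$ completes the proof.
\end{proof}

\subsection{Algebraization}
\begin{proof}[Proof of theorem \ref{core}]
By corollary \ref{reduce} we may keep the notation of this section. The $V$-point of $\gZ$ lifts to a sheet $\gY$ with $n=0$. By lemma \ref{spread}(iii) it suffices to show that $(A,s)$ spreads at the generic point of $\gY$.

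Let $d=\dim\gY$, and let $\F$ be the field of quotients of two sections of the same power of $\L$. It contains the function field $\F_0$ of the Zariski closure of the image of $\gY$ in $\A$. This closure has dimension $d'\geq d$ by lemma \ref{sheet}(iii). Suppose that $\F$ contains $i$ elements linearly independent over $\F_0$. Then $h^0(\gY,\L^j)\geq icj^{d'}$ for infinitely many $j$, with $c>0$ independent of $i$. By proposition \ref{growth}, $d'=d$ and $\F$ is finite over $\F_0$. Let $Z_0$ be the normalization of the closure in $\F$. Then $\gY$ maps to $Z_0$.

Scale $s_\ell$ to be integral. Its reduction modulo $\ell^m$, or modulo $I_m$ if $\ell=p$, lifts $\gY\to\A$ to a scheme that is affine and of finite type over $\A$. The bundle $\L$ is ample on that scheme, so the function field of the closure of the image lies in $\F$. Therefore $s_\ell$ is defined over $\F$ for $\ell\neq p$, and $s_p$ is defined over $W(\F)$. It remains to prove that $s_p$ is horizontal.

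Let $y$ be a closed point of $\gY$, with image $z_0\in Z_0$. The ring $\hat\O_{\gY,y}$ is finite over the normal domain $\hat\O_{Z_0,z_0}$ and has the same dimension. So $\F\cap\hat\O_{\gY,y}=\O_{Z_0,z_0}$, and $s_p$ is defined over $W(\O_{Z_0,z_0})$. The centre of $\End^0(A_x)$ commutes with $G$, so it acts on $A$ over $\gY$. Choose a smooth alteration $Z\to Z_0$ over which this action is defined, and a point $z$ over $z_0$. The action induces the slope grading. Hence $s_p$ is a Frobenius invariant element, over $W(\O_{Z,z}^{perf})$, of an $F$-isocrystal $D$ on $Z$ that has slope $0$ at $z$.

Choose coordinates $t_1,\dots,t_d$ at $z$, and a lift $\tilde\O$ of $\O_{Z,z}$ with Frobenius $t_j\mapsto t_j^p$. Expand $s_p=\sum a_it^i$ with $i\in\z[\frac1p]^d_{\geq0}$. The $a_i$ tend to $0$ as the denominator of $i$ grows. In a formal horizontal basis that agrees with the given one at $z$, we have $s_p=\sum c_it^i$ with $c_{pi}=\phi_z(c_i)$. If $i\neq0$, then $c_{i/p^n}=a_{i/p^n}$ for large $n$, and this tends to $0$. Since $\phi_z$ has slope $0$, we get $c_i=0$.

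So $s_p$ has integral exponents and is horizontal. The ring $W(\O_{Z,z}^{perf})$ is the completed direct sum of the modules $\tilde\O t^i$ with $i\in[0,1)^d$, so $s_p$ is defined over $\tilde\O$. By fact \ref{dieu}(d) it extends to a morphism of $F$-isocrystals on $Z$.
\end{proof}

\section{Proof of Main Theorem}

\subsection{Choice of structure}
Choose a polarization of $A$. The cycle $\alpha$ defines a class $s$ on $A$ over $k[[t]]$. Here $s_p$ commutes with Frobenius because horizontal extensions are unique. We first show that the generic fibre of $(A,s)$ spreads. For this we may enlarge $k$.

Spread out $A_0$, its polarization and $\alpha$ over a smooth $\f$-variety $U$ on which the Newton polygon is constant. Choose a closed point $y\in U$ and a local embedding $\O_{U,y}\subset\f[[z]]$. Enlarge $k$ so that it contains $\f((z))^{ac}$, compatibly with $\f(U)\subset k$. Let $\O$ be the valuation ring of $\f((z))^{ac}$.

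Let $H$ be the $h^1$ of the fibre at $y$, and let $\fg^+\subset\mathfrak{sp}(H)$ be the annihilator of $s_y$ in $\Mot$. By fact \ref{motives}(b) the form $\tr(ab)=-\tr(ab^*)$ is non-degenerate on $\fg^+$. So the stabilizer $G^+$ of $s_{y,p}$ in the symplectic group is reductive. Let $\fg$ be the derived algebra of $\fg^+$, and let $G\subset G^+$ be the corresponding connected group. For a suitable $E$, the pair $(H\otimes E,\fg\otimes E^+)$ is a split structure, which we call $y$. It has the invariant $s_y\otimes E$, and $G\subset G_y$.

\subsection{Choice of deformation}
Apply lemma \ref{dwork} first to the family over $\f[[z]]$, and then to $A$. We obtain $G$-torsors of trivializations of both isocrystals, such that the fibre of the second at $t=0$ is the pull-back of the first. Tensor both abelian schemes with $\O_E$, which is harmless by lemma \ref{spread}(i). After finite extensions the induced $G_y$-torsors are trivial. We choose trivializations that are normalized at $z=0$ and compatible at $t=0$.

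By lemma \ref{star}, the family $A'$ over $\O$ satisfies (T.1) and (T.2). Let $V\supset k[[t]]$ be a test ring, with $\varpi$ the variable $t$, and let $\iota:\O[\frac1z]\subset k\subset V$ be the inclusion. By the same lemma $A_V=g*\iota^*A'$, with $g\in G_y(L_V)$ and $g\equiv1\pmod{[\varpi]}$.

By fact \ref{dieu}(c) there is an automorphism $h$ over $L_\O$ with $hb\phi_yh^{-1}=\phi_y$ that is the identity at the closed point. It lies in $G_y$, by the argument in the proof of lemma \ref{sheet}. Take $a=0$ in (T.3). Regard $\iota(h)$ as an element over the factor $V$ of $R_0=\O\otimes V$, and put $u=\iota(h)^{-1}h$. Then $u(b\phi_y)u^{-1}=\iota(b)\phi_y$ and $\iota(u)=1$. So $u^{-1}gu$ satisfies (T.4): as Dieudonn\'e lattice take the image under $u^{-1}$ of that of $A_V$. By theorem \ref{core} and lemma \ref{transport}, the generic fibre of $(A,s)$ spreads.

\subsection{Conclusion}
\begin{proof}[Proof of theorem \ref{main}]
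By lemma \ref{spread}(ii) the generic fibre of $(A,s)$ comes from a point of a smooth variety $Z$ that is proper over $\A$. This point lies in the fibre of $Z\to\A$ over the $k((t))^{ac}$-point given by $A$. The abelian scheme is constant on that fibre, so the classes are locally constant on it. We may therefore move the point, within its connected component, to one that is finite over $k((t))$. By properness it extends to the ring of integers. The classes agree there, since they agree generically. Poincar\'e duality turns them into the sections in (i) and (ii).
\end{proof}

Corollary \ref{mono} follows from part (ii).

\begin{proof}[Proof of corollary \ref{locus}]
After an \'etale cover we have a map $S\to\A$. Suppose that $\cl_p(\alpha)$ extends along an arc, and let $Z\to\A$ be as in the last proof. Let $Z'$ be the normalization of a component of $Z\times_\A S$ to which the arc lifts, and let $Z'\to Z''\to S$ be the Stein factorization. Let $z\in Z''$ be the origin of the arc. The image of $\Spec\hat\O_{Z'',z}$ is a formal branch of a closed subvariety of $S$, and it contains the arc.

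Every arc in this branch lifts to $Z'$ after a finite extension, with its origin over $z$. The fibre over $z$ is connected, so on all of it the class equals $\cl_p(\alpha)$. Hence $\cl_p(\alpha)$ extends along the lifted arc. It then extends along the original arc too, because extending means that the horizontal section over the open unit disc is bounded, and this can be tested on a finite cover. Finally, there are only countably many maps $Z\to\A$ over $\f$, and each yields finitely many branches.
\end{proof}

\begin{appendix}
\section{Lemmas on loop groups}

\begin{lem}\label{loop}
Let $G$ be a product of Weil restrictions to $L$ of split reductive groups, and let $\mathcal I$ be an Iwahori group. Let $V$ be a valuation ring over $\f$ with algebraically closed fraction field $\Omega$. Every element of $G(L_\Omega)$ lies in $u\,\mathcal I(\Omega)$, where $u$ is a product of elements of $G(L)$ and of root elements $x_\beta(c[a])$, with $c$ constant and $a\in V$. If $V$ is a test ring, then $u\in G(L_V)$ can also be chosen congruent modulo $[\varpi]$ to an element of $G(L_\kappa)$.
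\end{lem}
\begin{proof}
By the Bruhat decomposition, the element is a product of elements of minimal parahoric groups $\mathcal P\supsetneq\mathcal I$ and an element of $G(L)$ that normalizes $\mathcal I$. We have $\mathcal P(\Omega)/\mathcal I(\Omega)=\mathbb P^1(\Omega)=\mathbb P^1(V)$. So each coset has a representative $\gamma x_\beta(c[a])$ with $\gamma\in\mathcal P(\f)$ and $a\in V$. Over a test ring it also has one with $\gamma\in\mathcal P(\kappa)$ and $a$ a non-unit. Treat the factors from left to right.
\end{proof}

\begin{lem}\label{finite}
Let $\B=\lim\B_m$ be a limit, with affine transition maps, of separated schemes of finite type over an $\f$-scheme $S$ of finite type. Let $Y\subset\B$ be a reduced closed subscheme. Suppose that $Y\to S$ satisfies the valuative criterion of properness, and that $Y$ is covered by the images of finitely many varieties. Then $Y\to\B_m$ is a closed immersion for large $m$.
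\end{lem}
\begin{proof}
The map $Y\to\B_m$ is affine and universally closed, hence integral. The scheme $Y$ has finitely many generic points, and their residue fields are finitely generated. By finiteness of normalization the map is finite. So $Y$ is of finite type, and the lemma follows.
\end{proof}

\begin{lem}\label{orbit}
In the notation of section \ref{basic}, let $F=b\phi$ be a geometric point of $\X_G$. Let $-\delta(F)$ be the sum of the negative slopes of $F$ on $\Lie G$. For large $m$ the orbit of $F$ in $X_m$ has dimension $\dim K/K^m+\delta(F)$. If $b$ has trivial Kottwitz invariant and a non-zero Newton point, then $\delta(F)\geq2$.
\end{lem}
\begin{proof}
Choose a small lattice $\gk'=\gk^+\oplus\gk^0\oplus\gk^-$ in $\Lie G$, split according to the signs of the slopes, with $F\gk^+\subset\gk^+$, $F\gk^0=\gk^0$ and $F\gk^-\supset\gk^-$. Then $1-F$ maps $\gk'$ onto $\gk''=\gk'+F\gk'$, and $\gk''/\gk'$ has length $\delta(F)$. By successive approximation the orbit of $F$ under $\exp\gk'$ is $(\exp\gk'')F$. It contains $K^mF$ for large $m$. The centralizer of $F$ in $K$ is profinite. So the stabilizers of $F\in X_m$ in $K$ and in $\exp\gk'$ differ by a finite index. This gives the dimension.

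For the last assertion we may, by Shapiro's lemma, treat a split group over a local field. Let $\nu$ be the dominant Newton point and $M$ its centralizer. By \cite{Ko}, $\nu$ is the projection to the centre of $M$ of an element $\mu$ of the coroot lattice. We have $\delta(F)=\langle2\rho-2\rho_M,\nu\rangle$. Write $2\rho-2\rho_M=\sum c_i\omega_i$, where $\omega_i$ runs through the fundamental weights of the simple roots $\beta_i$ outside $M$. Then $c_i=2-\langle2\rho_M,\beta_i^\vee\rangle\geq2$, and $\langle\omega_i,\nu\rangle=\langle\omega_i,\mu\rangle$ is a positive integer.
\end{proof}

\section{A lemma on Dwork's trivialization}

Put $\R^b=W(k)[[t]][\frac1p]$. This is the ring of bounded elements in the ring $\R$ of analytic functions on the open unit disc. Let $M$ be the isocrystal over $\R^b$ of a polarized abelian scheme over $k[[t]]$, and let $N$ be its special fibre. Let $\theta:N\otimes\R\to M\otimes\R$ be the horizontal trivialization. It commutes with Frobenius.

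\begin{lem}\label{dwork}
Let $s_p$ be a horizontal tensor on $M$ whose stabilizer $G^+\subset\Sp(N)$ is reductive, and let $G$ be the derived group of $G^{+\circ}$. Then $\theta G$ descends to a $G$-torsor of trivializations of $M$ over $\R^b$. If $G'\supset G$ is a product of Weil restrictions of split reductive groups, then the induced $G'$-torsor becomes trivial after a finite extension of $k[[t]]$.
\end{lem}
\begin{proof}
The ring $\R$ is faithfully flat over $\R^b$ \cite[\S2.3]{Bu1}. So the symplectic trivializations that respect $s_p$ form a $G^+$-torsor $\mathcal Q$. We must show that the image of $\theta$ in $\mathcal Q/G$ is defined over $\R^b$. Its image in the finite scheme $\mathcal Q/G^{+\circ}$ is, because $\R^b$ is integrally closed in $\R$. The fibre of $\mathcal Q/G$ over this section is a torsor under a torus. After a finite extension of the field of constants it is a product of trivial $\mathbb G_m$-torsors, since $\R^b$ is a principal ideal domain. The units of $\R$ are bounded, and the first assertion follows.

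The construction commutes with pull-back along any lift, fixing the origin, of a finite extension of $k[[t]]$. A $G'$-torsor amounts to torsors under split groups over rings $O[[t]][\frac1p]$, with $O$ a valuation ring finite over $W(k)$. Consider the henselizations of the rings $O[[t^{1/p^n}]]$ at their primes over $p$ of height one. Their union is a henselian discrete valuation ring with perfect residue field. By Steinberg's theorem the torsor becomes trivial over a finite unramified extension of its fraction field.

So, after a finite extension of $k[[t]]$, the torsor extends over the punctured spectrum of $O[[t]]$. By \cite[Th\'eor\`eme 6.13]{CTS} it extends over the closed point. It is then trivial by Hensel's lemma.
\end{proof}
\end{appendix}

\end{document}
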